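\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathrm E}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\fil}{\mathrm{fill}}

\title{Polymer Dynamics via Blocks: Almost-Linear-Time Sampling\\ in the Ordered Phase of the Random-Field Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

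\begin{abstract}
Low-temperature algorithms for spin systems describe a configuration by its polymers, the connected regions where it departs from a ground state. They require the weight of a polymer to decay exponentially in its size, and disorder destroys this decay. The standard example is the random-field Ising model. It is ordered in dimension $d\ge3$ at low temperature and weak disorder, but it contains regions of polylogarithmic size in which the opposite phase wins. We give a new condition, the thin polymer condition, which constrains only the typical shape of polymers and allows such regions. Under this condition, a block dynamics converges from the ground state in almost linearly many steps, each of which takes subpolynomial time. We prove that the random-field Ising model satisfies the condition in every dimension $d\ge3$ at low temperature and weak disorder. This gives a sampler with running time $n^{1+o(1)}$ and an FPRAS for the partition function. To our knowledge, these are the first polynomial-time algorithms in the ordered phase of the model. We also prove that Glauber dynamics, and every other chain with small moves, needs superpolynomial time in this regime.
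\end{abstract}

\section{Introduction}

A spin system at low temperature usually stays close to one of a few ground states. Statistical physics exploits this by recording only the deviations from a ground state, called polymers, and by showing that large polymers are rare. In the past years, the same description has led to efficient algorithms in many regimes where local Markov chains mix slowly. These algorithms need large polymers to be unlikely \emph{everywhere} in the graph. Systems with impurities need not behave in this way. They can be ordered and still contain places where a large deviation is the preferred state. We ask whether such systems remain tractable, and we answer this for the best-studied one.

Let $\beta>0$, let $\Lambda\subset\Z^d$ be a set of $n\ge2$ sites, and let $h\in\mathbb R^\Lambda$. A \emph{configuration} is a map $\sigma\colon\Z^d\to\{-1,+1\}$ that equals $+1$ outside $\Lambda$. The \emph{Ising model} with field $h$ and plus boundary has the weights, partition function, and Gibbs distribution
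\[
w_h(\sigma)=\exp\Big(\beta\sum_{uv}\sigma_u\sigma_v+\beta\sum_{v\in\Lambda}h_v\sigma_v\Big),\qquad
Z(h)=\sum_\sigma w_h(\sigma),\qquad \mu_h(\sigma)=\frac{w_h(\sigma)}{Z(h)},
\]
where $uv$ ranges over the lattice edges that meet $\Lambda$. We drop the index $h$ when it is fixed. We write $M(\sigma)$ for the set of sites with spin $-1$. The \emph{polymers} of a pair $(\sigma,\sigma')$ are the connected components of $M(\sigma)\cup M(\sigma')$.

We call $h$ a \emph{random field of strength $\eta$} if the $h_v$ are independent, symmetric, and satisfy $\E[\e^{\lambda h_v}]\le\e^{\lambda^2\eta^2/2}$ for all $\lambda\in\mathbb R$. Examples are Gaussian fields of variance $\eta^2$ and uniform $\pm\eta$ fields. For $d\ge3$, large $\beta$, and small $\eta$, the resulting \emph{random-field Ising model} (RFIM) has long-range order. This was predicted by Imry and Ma~\cite{IM} and proved in~\cite{Imb,BK}; see also~\cite{DZ}.

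The algorithm receives $h$ and an $\eps\in(0,1]$, and it has one of two tasks.
\begin{enumerate}
\item[(1)] \emph{$\eps$-approximate sampling}: output a configuration whose law has total-variation distance at most $\eps$ from $\mu$.
\item[(2)] \emph{Randomized $\eps$-approximation}: output a number that lies in $[(1-\eps)Z,(1+\eps)Z]$ with probability at least $3/4$.
\end{enumerate}

\subsection{Known Algorithmic Results}

If all fields have the same sign, there is an FPRAS on every graph~\cite{JS}. With mixed signs, the problem on general graphs is equivalent to \#BIS, the problem of counting independent sets in bipartite graphs~\cite{GJ}. Three approaches are relevant to random fields.

\paragraph{(i) Conditions on Polymer Weights.}
Helmuth, Perkins, and Regts~\cite{HPR} obtained low-temperature algorithms on lattices by truncating the cluster expansion, and Jenssen, Keevash, and Perkins~\cite{JKP} did so on expanders. Chen et al.~\cite{CGG} introduced a Markov chain on polymers. Friedrich, G\"obel, Krejca, and Pappik~\cite{FGKP} introduced the clique dynamics, which works under a weaker condition on the weights. In the applications of all these methods, exponential decay of the weights allows the algorithm to discard polymers with more than $O(\log n)$ sites.

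\paragraph{(ii) Spatial Mixing and Markov Chains.}
Helmuth, Perkins, and Petti~\cite{HPP} gave algorithms for the RFIM with large disorder. El Alaoui, Eldan, Gheissari, and Piana~\cite{AEGP} gave a polynomial-time sampler on $\Z^d$ whenever the averaged influence of boundary conditions decays exponentially. Both results concern regimes without long-range order. For models without disorder, Gheissari and Sinclair~\cite{GS} showed that Glauber dynamics mixes within a phase when it starts from a ground state. Galanis and \v Stefankovi\v c~\cite{GSt}, building on~\cite{HMRW}, derived such results on random regular graphs from the geometry of the disagreements between two independent samples.

\paragraph{(iii) Subexponential Algorithms.}
Liu and Yin~\cite{LY} recently gave an algorithm with running time $\exp(\widetilde O(n^{1/3}))$ for \#BIS and for all log-supermodular weights. It covers the Ising model with arbitrary fields.

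\paragraph{The Obstacle in the Ordered Phase.}
The fields in a cube of side $r$ outweigh its surface energy with probability $\exp(-\Theta(r^{d-2}))$. One therefore expects cubes of side about $(\ln n)^{1/(d-2)}$ in which the minus phase wins. Theorem~\ref{thm:slow} confirms this. For $d=3$, such a cube has about $(\ln n)^3$ sites and a surface of about $(\ln n)^2$. It cannot be discarded, and both brute force and local dynamics spend superpolynomial time on it.

\subsection{Our Results}

We replace conditions on weights by a condition on the shape of typical polymers. A \emph{layer} is a set $\{x\in\Z^d\mid x_i=z\}$.

\begin{condition}[Thin Polymers]\label{cond}
Let $\delta\in(0,1)$, let $L$ be a positive integer, and put
\[
a=L^{1-\delta}\qquad\text{and}\qquad\rho=\big\lfloor a^{3/(d-1)}\big\rfloor.
\]
A set $K\subset\Z^d$ is \emph{thin} if $|K|\le L^4$ and, among any $\rho$ consecutive parallel layers, one contains at most $a$ sites of $K$. The model \emph{satisfies the thin polymer condition at scale $L$} if $|h_v|\le a$ for all $v\in\Lambda$ and, with probability at least $1-\e^{-L}$, all polymers of two independent samples from $\mu$ are thin.
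\end{condition}

We use the condition with $L$ of order $\ln(n/\eps)$. It concerns a single Gibbs distribution and involves no worst-case boundary conditions. For small $\delta$ and large $L$, every set of $O(L)$ sites is thin. Thus the condition covers polymers with exponential tails, but it also admits much larger ones.

\begin{theorem}\label{thm:alg}
Fix $d\ge3$, $\beta>0$, and $\delta\in(0,1)$. There is an $L_0$ with the following property. Suppose that the model satisfies the thin polymer condition at a scale $L\ge\max\{L_0,5\ln(10n/\eps)\}$. Then we can sample $\eps$-approximately from $\mu$ in time $n\exp(O(L^{1-\delta/2}))$, and we can compute a randomized $\eps$-approximation of $Z$ in time $(n/\eps)^2\exp(O(L^{1-\delta/2}))$.
\end{theorem}

\begin{theorem}\label{thm:rfim}
For each $d\ge3$, there are $\beta_0,\eta_0,L_0>0$ such that the following holds for all $\beta\ge\beta_0$, all finite $\Lambda\subset\Z^d$, and all random fields of strength $\eta\le\eta_0$. With probability at least $1-1/n$ over $h$, the model satisfies the thin polymer condition with $\delta=1/(100d)$ at every scale $L\ge\max\{L_0,\ln n\}$.
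\end{theorem}

Together, the two theorems give our main result.

\begin{corollary}\label{cor:main}
Fix $d\ge3$, $\beta\ge\beta_0$, and $\eta\le\eta_0$. With probability at least $1-1/n$ over the random field, for all $\eps\in(0,1]$, we can sample $\eps$-approximately from the RFIM in time $n\cdot(n/\eps)^{o(1)}$, and we can compute a randomized $\eps$-approximation of its partition function in time $(n/\eps)^{2+o(1)}$.
\end{corollary}

Our Markov chain resamples blocks of polylogarithmic size. The next theorem shows that moves of this size are necessary.

\begin{theorem}\label{thm:slow}
For each $d\ge3$, there are $\beta_0,\eta_0>0$ such that, for all $\beta\ge\beta_0$ and $0<\eta\le\eta_0$, there is a $c>0$ with the following property. Let $\Lambda$ be a cube and let $h$ be Gaussian with variance $\eta^2$. With probability $1-o(1)$ over $h$, every Markov chain with stationary distribution $\mu$ that changes at most $c(\ln n)^{d/(d-2)}$ spins per step has mixing time at least
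\[
\exp\big(c(\ln n)^{(d-1)/(d-2)}\big).
\]
Glauber dynamics needs this many steps even when it starts from the all-plus configuration.
\end{theorem}

Table~\ref{tab} compares our running times with earlier ones. We do not reach temperatures near the critical point, and we do not give an FPRAS for worst-case fields. We have not optimized $\delta$, and our bounds are asymptotic.

\begin{table}[t]
\centering
\caption{Time for sampling from the RFIM with inverse-polynomial error. The new bound in the second row is for the infinite-volume distribution restricted to $n$ sites.}\label{tab}
\medskip
\begin{tabular}{p{5.6cm}p{5cm}l}
\toprule
\textbf{Regime}&\textbf{Previous bound}&\textbf{New bound}\\
\midrule
$d\ge3$, low temperature and weak disorder&no polynomial bound known; $\exp(\widetilde O(n^{1/3}))$ for all fields~\cite{LY}&$n^{1+o(1)}$\\
$d\in\{2,3\}$, weak spatial mixing&polynomial~\cite{AEGP}&$n^{1+o(1)}$\\
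\bottomrule
\end{tabular}
\end{table}

Several of our tools are borrowed. The mixing analysis follows the scheme of~\cite{GSt}: a weak Poincar\'e inequality from two independent samples, followed by annealing and a monotone comparison. It also uses the cutwidth bound of~\cite{BKMP} and a comparison with small boxes as in~\cite{GS}. The Peierls argument flips spins and fields together, as Ding and Zhuang~\cite{DZ} do, and it uses the coarse graining of Fisher, Fr\"ohlich, and Spencer~\cite{FFS}.

Three ingredients are new. We cut polymers along thin layers, so that one step of the chain moves a whole piece. We implement that step by nesting the algorithm of~\cite{LY} inside a recursive dissection. Finally, we prove a Peierls estimate for \emph{parts} of a polymer. The last two are both needed for $d=3$, where the direct estimates give only superpolynomial bounds.

\subsection{Outline}

Section~\ref{sec:pre} fixes notation. Section~\ref{sec:dyn} defines the Markov chain and bounds its convergence time. Section~\ref{sec:alg} turns it into algorithms, and Section~\ref{sec:rf} studies the polymers of the RFIM. The proofs are in the appendix.

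\section{Preliminaries}\label{sec:pre}

The letters $C$ and $c$ denote positive constants that depend only on $d$ and may change from line to line, except in Theorem~\ref{thm:slow} and Proposition~\ref{prop:wsm}. Constants in $O(\cdot)$ may also depend on $\beta$ and $\delta$. As in~\cite{LY}, arithmetic on reals, $\exp$, $\ln$, and uniform draws from $(0,1)$ have unit cost.

\subsection{Restricted Gibbs Distributions}

For $U\subseteq\Lambda$, let $\mu_U^\sigma$ be $\mu$ conditioned on agreeing with $\sigma$ outside $U$. If $\sigma$ is all-plus, we write $\mu_U$. This is the Gibbs distribution of the model on $U$. We use the standard monotonicity of ferromagnets~\cite[Chapter~3]{FV} in the following form, where $\preceq$ is stochastic domination:
\begin{equation}\label{eq:mono}
\text{if }\sigma\le\tau,\ U'\subseteq U,\text{ and }\tau=+1\text{ on }U\setminus U',\text{ then }\mu_U^\sigma\preceq\mu_{U'}^\tau.
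\end{equation}
If $|h_v|\le a$, then $\sigma_v=+1$ has probability at least $1/\kappa$ under any conditioning of the other spins, where
\[
\kappa=1+\e^{2\beta(2d+a)}.
\]
Subsets of thin sets are thin, and $\mu\preceq\mu_U$. This gives the following observation.

\begin{observation}\label{obs}
If the model on $\Lambda$ satisfies the thin polymer condition at scale $L$, then so does the model on each $U\subseteq\Lambda$.
\end{observation}

\subsection{Log-Supermodular Weights}

A positive function $\Psi$ on $\{0,1\}^k$ is \emph{log-supermodular} if $\Psi(x\wedge y)\Psi(x\vee y)\ge\Psi(x)\Psi(y)$ for all $x,y$. Equivalently, all mixed second differences of $\ln\Psi$ are non-negative. Ising weights are log-supermodular, and summing out variables preserves the property~\cite{AD}.

\begin{theorem}[{Liu and Yin~\cite[Theorem 1.2]{LY}}]\label{thm:LY}
Let $k\ge2$, and let $\Psi\colon\{0,1\}^k\to\mathbb Q_{>0}$ be log-supermodular with values of bit length at most $b$. For $\xi,\varphi\in(0,1/2]$, a randomized algorithm that accesses $\Psi$ only by evaluating it approximates $\sum_x\Psi(x)$ with relative error $\xi$ and failure probability $\varphi$. Its number of operations and evaluations is at most
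\[
\exp\big(O(k^{1/3}\ln^{4/3}(k+b))\big)\cdot\poly(k,b,1/\xi,\ln(1/\varphi)).
\]
\end{theorem}

\section{Polymer Dynamics}\label{sec:dyn}

Throughout this section, the model satisfies the thin polymer condition at scale $L$. For $v\in\Lambda$, define the \emph{block} $B_v=\{u\in\Lambda\mid\|u-v\|_\infty\le\rho\}$.

\begin{definition}[Polymer Block Dynamics]\label{def:chain}
Let $U\subseteq\Lambda$. From a state $\sigma$ that equals $+1$ outside $U$, the chain $P_U$ takes the following step:
\begin{enumerate}
\item choose $v\in\Lambda$ uniformly at random;
\item draw the next state from $\mu^\sigma_{B_v\cap U}$.
\end{enumerate}
\end{definition}

The algorithm runs $P_\Lambda$. The other chains serve the analysis. Each $P_U$ is an average of orthogonal projections in $L^2(\mu_U)$, so it is reversible and its spectrum lies in $[0,1]$. Let $\cE_U(f)=\langle f,(I-P_U)f\rangle_{\mu_U}$ be its Dirichlet form. Thin polymers give a Poincar\'e inequality up to a small additive error.

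\begin{lemma}\label{lem:wpi}
For all non-empty $U\subseteq\Lambda$ and all functions $f$ with values in $[0,1]$,
\[
\Var_{\mu_U}(f)\le2n|U|^2\e^{8\beta da}\,\cE_U(f)+\tfrac12\e^{-L}.
\]
\end{lemma}

We apply this only to sets of polylogarithmic size. The next lemma shows why that suffices.

\begin{lemma}\label{lem:local}
For $v\in\Lambda$, let $U(v)=\{u\in\Lambda\mid\|u-v\|_\infty\le L^4\}$. Then
\[
0\le\mu_{U(v)}(\sigma_v=+1)-\mu(\sigma_v=+1)\le\e^{-L}.
\]
\end{lemma}

The two lemmas yield the main result of this section.

\begin{theorem}\label{thm:mix}
If $L$ is sufficiently large in terms of $d$, $\beta$, and $\delta$, then, after $n\exp(O(L^{1-\delta}))$ steps from the all-plus configuration, $P_\Lambda$ has total-variation distance at most $n\e^{-L/3}$ from $\mu$.
\end{theorem}

\section{Algorithmic Results}\label{sec:alg}

\subsection{Sampling From the Gibbs Distribution}

It remains to carry out one step of the chain. We assume nothing about the inside of a block, which may contain both phases and an arbitrary interface between them. Applying Theorem~\ref{thm:LY} to a whole block of side $s$ gives the exponent $s^{d/3}$. We apply it only to separating layers, as in nested dissection~\cite{Geo}.

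\begin{lemma}\label{lem:block}
Fix $d\ge2$ and $\beta>0$, and let $L$ be sufficiently large. Let $B$ be contained in a cube of side $s\le3L^2$, and let $|h_v|\le L$ on $B$. For every $\sigma$, we can sample $\e^{-3L}$-approximately from $\mu_B^\sigma$ in time $\exp\big(s^{(d-1)/3}(\ln L)^{O(1)}\big)$.
\end{lemma}

Condition~\ref{cond} chooses $\rho$ so that $\rho^{(d-1)/3}\le L^{1-\delta}$. Thus Theorem~\ref{thm:mix} and Lemma~\ref{lem:block} give the sampler of Theorem~\ref{thm:alg}.

\subsection{Approximation of the Partition Function}

Order the sites as $v_1,\dots,v_n$, let $\Lambda_j=\{v_1,\dots,v_j\}$, and let $p_j=\mu_{\Lambda_j}(\sigma_{v_j}=+1)$. Writing $\mathbf 1$ for the all-plus configuration, we have
\begin{equation}\label{eq:prod}
Z=w(\mathbf 1)\Big/\prod\nolimits_{j=1}^np_j.
\end{equation}
By Observation~\ref{obs} and Lemma~\ref{lem:local}, each $p_j$ can be estimated by sampling in a box of polylogarithmic size. This gives the second part of Theorem~\ref{thm:alg}.

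\subsection{Comparison to Weak Spatial Mixing}

In low dimensions, Lemma~\ref{lem:block} also gives almost-linear time in the regime studied in~\cite{AEGP}. Let $I_r(v)$ be the difference between the probabilities of $\sigma_v=+1$ under plus and under minus boundary on the cube of radius $r$ around $v$.

\begin{proposition}\label{prop:wsm}
Let $d\in\{2,3\}$, and let $h$ be an i.i.d.\ random field on $\Z^d$ of any fixed strength. Suppose that $\E[I_r(0)]\le C\e^{-cr}$ for some $C,c>0$ and all $r$. For every set $\Lambda$ of $n$ sites, with probability at least $1-1/n$ over $h$, for all $\eps\in(0,1]$, we can sample $\eps$-approximately from the restriction of the infinite-volume Gibbs distribution to $\Lambda$ in time $n\cdot(n/\eps)^{o(1)}$.
\end{proposition}

For $d=2$ and Gaussian fields, the hypothesis holds at every temperature and every positive variance~\cite{DX,AHP}.

\section{Polymers in a Random Field}\label{sec:rf}

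For a finite $W\subset\Z^d$, let $\partial W$ be the set of sites of $W$ with a neighbor outside $W$, and let $\partial_eW$ be the set of edges leaving $W$. Two sites are \emph{$*$-adjacent} if their $\ell_\infty$-distance is $1$. The \emph{gain} of flipping $W$ in $\sigma$ is
\[
g(W,\sigma)=-\sum\nolimits_{uv\in\partial_eW}\sigma_u\sigma_v.
\]

We need a Peierls estimate for sets whose boundary is not connected. For a set $R$ of at most $k$ \emph{roots}, let $\cW(R,k)$ consist of all finite $W$ such that $\partial W\subseteq F$ for some set $F$ of at most $k$ sites, each of whose $*$-components meets $R$. Let $E(R,k,V)$ be the event that some $W\in\cW(R,k)$ satisfies $W\subseteq\Lambda$, $|W|\le V$, and $g(W,\sigma)\ge k/4$.

\begin{lemma}\label{lem:peierls}
Let $d\ge3$, let $\beta$ be sufficiently large, and let $\eta$ be sufficiently small, in terms of $d$. With probability at least $1-2\exp(-ck^2/(\eta^2V))$ over $h$, we have $\mu_h(E(R,k,V))\le\e^{-\beta k/8}$. In particular, if $V\ge k$, then
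\begin{equation}\label{eq:avg}
\E\big[\mu_h(E(R,k,V))\big]\le3\e^{-k^2/V}.
\end{equation}
\end{lemma}

Applied to a whole polymer, the lemma bounds its surface by $O(L^{(d-1)/(d-2)})$. For $d\ge4$, this already implies that the polymer is thin. For $d=3$, it narrowly fails to do so, because a strong fluctuation of the field in one place could pay for a long thick arm elsewhere. We exclude this by flipping only well-chosen slabs of the arm. Their union has a large surface and a small volume.

\begin{lemma}\label{lem:thin}
Let $d\ge3$ and $\delta=1/(100d)$. Let $\beta$ and $L$ be sufficiently large and $\eta$ sufficiently small, in terms of $d$. Let $\Lambda$ be a cube and $v\in\Lambda$. Draw $h$, and then draw $\sigma,\sigma'$ independently from $\mu_h$. The probability that $v$ lies in a polymer that is not thin is at most $2\e^{-4L}$.
\end{lemma}

Theorem~\ref{thm:rfim} follows by a union bound. For Theorem~\ref{thm:slow}, we use Lemma~\ref{lem:peierls} once more, to show that creating many minus spins has a cost of surface order.

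\begin{lemma}\label{lem:vol}
For each $d\ge3$, there is a $c_0>0$ such that the following holds for all sufficiently small $\alpha>0$. Let $\beta$ be sufficiently large and $\eta$ sufficiently small, in terms of $d$ and $\alpha$. Let $Q\subseteq\Lambda$ be cubes, where $Q$ has side $r$. With probability $1-o(1)$ over $h$ as $r\to\infty$, uniformly in $Q$ and $\Lambda$,
\[
\mu_h\big(|M(\sigma)\cap Q|>\alpha r^d\big)\le\exp\big(-c_0\beta\alpha^{(d-1)/d}r^{d-1}\big).
\]
\end{lemma}

\begin{thebibliography}{99}\small
\bibitem{AD} R. Ahlswede and D. E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete}, 1978.
\bibitem{AHP} M. Aizenman, M. Harel, and R. Peled. Exponential decay of correlations in the 2D random field Ising model. \emph{J. Stat. Phys.}, 2020.
\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel, and Y. Peres. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields}, 2005.
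\bibitem{BK} J. Bricmont and A. Kupiainen. Phase transition in the 3d random field Ising model. \emph{Comm. Math. Phys.}, 1988.
\bibitem{CGG} Z. Chen, A. Galanis, L. A. Goldberg, W. Perkins, J. Stewart, and E. Vigoda. Fast algorithms at low temperatures via Markov chains. \emph{Random Structures Algorithms}, 2021.
\bibitem{DX} J. Ding and J. Xia. Exponential decay of correlations in the two-dimensional random field Ising model. \emph{Invent. Math.}, 2021.
\bibitem{DZ} J. Ding and Z. Zhuang. Long range order for random field Ising and Potts models. \emph{Comm. Pure Appl. Math.}, 2024.
\bibitem{AEGP} A. El Alaoui, R. Eldan, R. Gheissari, and A. Piana. Fast relaxation of the random field Ising dynamics. arXiv:2311.06171.
\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich, and T. Spencer. The Ising model in a random magnetic field. \emph{J. Stat. Phys.}, 1984.
\bibitem{FV} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.
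\bibitem{FGKP} T. Friedrich, A. G\"obel, M. S. Krejca, and M. Pappik. Polymer dynamics via cliques: New conditions for approximations. \emph{Theoret. Comput. Sci.}, 2023.
\bibitem{GSt} A. Galanis and D. \v Stefankovi\v c. Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416.
\bibitem{Geo} A. George. Nested dissection of a regular finite element mesh. \emph{SIAM J. Numer. Anal.}, 1973.
\bibitem{GS} R. Gheissari and A. Sinclair. Low-temperature Ising dynamics with random initializations. \emph{STOC}, 2022.
\bibitem{GJ} L. A. Goldberg and M. Jerrum. The complexity of ferromagnetic Ising with local fields. \emph{Combin. Probab. Comput.}, 2007.
\bibitem{HPP} T. Helmuth, W. Perkins, and S. Petti. Approximation algorithms for the random field Ising model. \emph{SIAM J. Discrete Math.}, 2023.
\bibitem{HPR} T. Helmuth, W. Perkins, and G. Regts. Algorithmic Pirogov--Sinai theory. \emph{Probab. Theory Related Fields}, 2020.
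\bibitem{HMRW} B. Huang, S. Mohanty, A. Rajaraman, and D. X. Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. \emph{STOC}, 2025.
\bibitem{Imb} J. Z. Imbrie. The ground state of the three-dimensional random-field Ising model. \emph{Comm. Math. Phys.}, 1985.
\bibitem{IM} Y. Imry and S.-k. Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.}, 1975.
\bibitem{JKP} M. Jenssen, P. Keevash, and W. Perkins. Algorithms for \#BIS-hard problems on expander graphs. \emph{SIAM J. Comput.}, 2020.
\bibitem{JS} M. Jerrum and A. Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.}, 1993.
\bibitem{JVV} M. Jerrum, L. Valiant, and V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.}, 1986.
\bibitem{LY} J. Liu and Y. Yin. Approximating \#BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.
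\bibitem{Tim} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.}, 2013.
\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\end{thebibliography}

\appendix

\section{Appendix: Polymer Dynamics}

\begin{proof}[Proof of Lemma~\ref{lem:wpi}]
Let $\pi=\mu_U$, let $\sigma,\sigma'$ be independent samples from $\pi$, and let $D\subseteq U$ be the set where they differ. Call the pair \emph{good} if all components of $D$ are thin. Each component of $D$ lies in a polymer. By Observation~\ref{obs}, the pair is good with probability at least $1-\e^{-L}$.

\emph{Cutting the disagreements.} Let $K$ be a thin component of $D$. For each direction $i$, let $T_i$ be the set of all $z$ such that the layer $\{x_i=z\}$ contains at most $a$ sites of $K$. Consecutive elements $z<z'$ of $T_i$ define intervals $(z,z']$ of length at most $\rho$. Products of these intervals, called cells, partition $\Z^d$. Order the cells lexicographically, and consider the cells up to and including a cell $I_1\times\dots\times I_d$.

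Consider an edge of $K$ that leaves this initial segment. It has the form $(u,u+e_i)$ with $u$ in the segment. The cells of its endpoints differ only in coordinate $i$, so $I_i$ is the $i$-th interval of one of them. Hence, if $I_i=(z,z']$, then $u_i\in\{z,z'\}$. It follows that at most $2da$ edges of $K$ leave the segment.

Treat the components of $D$ one after another in a fixed order, and list their non-empty intersections with their cells. After padding with empty sets, we obtain a partition $D_1,\dots,D_{|U|}$ of $D$ that depends only on $D$. Each part lies in $B_v\cap U$ for some $v\in U$. For each $j$, at most $2da$ edges join $D_{\le j}$ to $D_{>j}$.

\emph{Paths.} Let $(\sigma^j,\tau^j)$ arise from $(\sigma,\sigma')$ by exchanging the two configurations on $D_{\le j}$. For fixed $j$, this map preserves $D$, so it is an involution on good pairs. It does not change the sum of the field terms of the two configurations. It changes the sum of their edge terms only on edges between $D_{\le j}$ and $D_{>j}$, by at most $4\beta$ per edge. Therefore,
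\begin{equation}\label{eq:swap}
\pi(\sigma)\pi(\sigma')\le\e^{8\beta da}\pi(\sigma^j)\pi(\tau^j).
\end{equation}
Let $\Pi_vf(x)$ be the expectation of $f$ under $\mu^x_{B_v\cap U}$, and let $G=\sum_{v\in U}(f-\Pi_vf)^2$. Then $\E_\pi[G]\le n\cE_U(f)$. Since $\sigma^{j-1}$ and $\sigma^j$ differ only inside one block, some $\Pi_vf$ with $v\in U$ takes the same value on both. Thus $(f(\sigma^{j-1})-f(\sigma^j))^2\le2G(\sigma^{j-1})+2G(\sigma^j)$. By Cauchy--Schwarz and~\eqref{eq:swap},
\[
\E\big[(f(\sigma)-f(\sigma'))^2\,\mathbf 1_{\text{good}}\big]\le4|U|^2\e^{8\beta da}\,\E_\pi[G].
\]
The other pairs contribute at most $\e^{-L}$, and $\Var_\pi(f)=\frac12\E[(f(\sigma)-f(\sigma'))^2]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The first inequality is~\eqref{eq:mono}. For the second, let $U=U(v)$ and $\sigma\sim\mu$. Reveal the union $S$ of all components of $M(\sigma)$ that meet $\Lambda\setminus U$. This reveals the spins on $\Lambda\setminus U$, on $S$, and on the neighbors of $S$. All revealed spins outside $S$ equal $+1$. The unrevealed set $I\subseteq U$ therefore has plus boundary, and the conditional law on it is $\mu_I$.

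If $v\notin S$, then either $v$ is revealed and has spin $+1$, or $v\in I$ and $\mu_I(\sigma_v=+1)\ge\mu_U(\sigma_v=+1)$. Hence $\mu(\sigma_v=+1)\ge\mu_U(\sigma_v=+1)-\mu(v\in S)$. If $v\in S$, then $M(\sigma)$ has a component with more than $L^4$ sites. This has probability at most $\e^{-L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Let $q=(2L^4+1)^d$, $A=2nq^2\e^{8\beta da}$, $t=\lceil AL\rceil$, and $T=qt$. Note that $T=n\exp(O(L^{1-\delta}))$.

\emph{Decay of variance.} Let $|U|\le q$, and let $f$ have values in $[0,1]$. The spectrum of $P_U$ lies in $[0,1]$, so $\Var(P_Uf)\le\Var(f)-\cE_U(f)$. By Lemma~\ref{lem:wpi},
\[
\Var(P_Uf)-\tfrac12\e^{-L}\le(1-1/A)\big(\Var(f)-\tfrac12\e^{-L}\big).
\]
Iterating gives $\Var(P_U^tf)\le\e^{-L}$. If a distribution $\nu$ satisfies $\nu\le\kappa\mu_U$ pointwise, then Cauchy--Schwarz shows that $\nu P_U^t$ is within distance $\sqrt{\kappa\e^{-L}}$ of $\mu_U$.

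\emph{Annealing.} Fix $v\in\Lambda$, and choose sets $\emptyset=U_0\subset U_1\subset\dots\subset U_m=U(v)$ that grow by one site at a time. Then $m\le q$. The distribution $\mu_{U_{j-1}}$ is $\mu_{U_j}$ conditioned on one spin being $+1$, so $\mu_{U_{j-1}}\le\kappa\mu_{U_j}$. Let $Y$ start from the all-plus configuration and take $t$ steps of each of $P_{U_1},\dots,P_{U_m}$, followed by steps of $P_{U_m}$ until time $T$. The errors of the stages add up, so $Y_T$ is within distance $q\sqrt{\kappa\e^{-L}}$ of $\mu_{U(v)}$.

\emph{Comparison.} Let $X$ follow $P_\Lambda$ from the all-plus configuration. If $X$ and $Y$ choose the same sites, then~\eqref{eq:mono} gives a coupling with $X_T\le Y_T$. Together with Lemma~\ref{lem:local}, this shows for large $L$ that
\[
\Pr[X_T(v)=+1]-\mu(\sigma_v=+1)\le q\sqrt{\kappa\e^{-L}}+\e^{-L}\le\e^{-L/3}.
\]
Finally, \eqref{eq:mono} couples $X$ with a stationary copy $X^*$ so that $X^*_T\le X_T$. The left-hand side above is then the probability that $X_T(v)\ne X_T^*(v)$. A union bound over $v$ finishes the proof.
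\end{proof}

\section{Appendix: Algorithmic Results}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
\emph{Counting.} A subproblem consists of a box and a set of free sites in it, with all other spins fixed. Its partition function $Z'$ includes the fields of the free sites and the edges that meet them. We estimate $\ln Z'$ with additive error $\xi\le1$ and failure probability $\varphi$. Boxes with at most one site are solved directly.

Otherwise, take the middle layer orthogonal to a longest side of the box. Let it contain $k\le s^{d-1}$ free sites, and identify their spins with $x\in\{0,1\}^k$. The contribution $Z'_x$ of $x$ to $Z'$ is an explicit factor times the partition functions of two subproblems, one on each side of the layer. If $k\le1$, we sum over $x$ directly, using recursive calls with error $\xi/2$ and failure probability $\varphi/4$.

Let $k\ge2$ and $\xi'=\xi/(6k^2)$. To evaluate at $x$, make two recursive calls with error $\xi'/3$ and failure probability $\varphi2^{-k-2}$. From their results, compute a rational number $\Psi(x)$ of bit length $\poly(L)$ such that, if both calls succeed,
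\begin{equation}\label{eq:slack}
\big|\ln\Psi(x)-\ln Z'_x-2\xi'|x|^2\big|\le\xi',
\end{equation}
where $|x|$ is the number of ones. We store each value when it is first computed. The algorithm then behaves as if the whole table $\Psi$ had been drawn in advance, and \eqref{eq:slack} holds for all $x$ with probability at least $1-\varphi/2$.

On this event, $\Psi$ is log-supermodular. Indeed, $x\mapsto Z'_x$ is log-supermodular, the term $2\xi'|x|^2$ adds $4\xi'$ to every mixed second difference, and the errors subtract at most $4\xi'$. Moreover, $|\ln\sum_x\Psi(x)-\ln Z'|\le(2k^2+1)\xi'\le\xi/2$. We apply Theorem~\ref{thm:LY} to $\Psi$ with relative error $\xi/4$ and failure probability $\varphi/2$. We stop it if it exceeds its time bound, which can only happen when the table is invalid.

The recursion has depth $O(\ln L)$. Suppose that initially $1/\xi$ and $\ln(1/\varphi)$ are at most $\poly(L)$. Then $1/\xi\le\exp(O(\ln^2L))$ and $\ln(1/\varphi)\le\poly(L)$ throughout. Each call therefore uses $\exp(s^{(d-1)/3}(\ln L)^{O(1)})$ operations and recursive calls. The total time has the same form.

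\emph{Sampling.} We use rejection sampling as in~\cite{JVV}. Let $m=|B|$ and order the sites of $B$. For each assignment $y$ to an initial segment of the sites, let $\widehat Z_y$ estimate the total weight of its extensions up to a factor $\e^{\pm1/m}$, with failure probability $\e^{-4L}2^{-m-1}$. These values are also computed on demand and stored. All of them are valid with probability at least $1-\e^{-4L}$.

Draw the spins one at a time, with probabilities proportional to the estimates of the two extensions. If the estimates are valid, the probability $p(\tau)$ of drawing $\tau$ is within a factor $\e^2$ of $\mu_B^\sigma(\tau)$. Accept $\tau$ with probability $\e^{-3}w(\tau)/(\widehat Z_\emptyset\,p(\tau))$, which lies in $[\e^{-6},1]$. An accepted sample has law exactly $\mu^\sigma_B$, and $O(L)$ trials all fail with probability at most $\e^{-4L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
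Run $P_\Lambda$ for the $T$ steps of Theorem~\ref{thm:mix}, implementing each step by Lemma~\ref{lem:block} with $s=2\rho+1$. For large $L$, the error is at most $n\e^{-L/3}+T\e^{-3L}\le2n\e^{-L/3}\le\eps$. The time is $n\exp(L^{1-\delta}(\ln L)^{O(1)})\le n\exp(O(L^{1-\delta/2}))$.

For counting, we estimate each $p_j$ in~\eqref{eq:prod}. Apply the sampler, with the same $L$, to the model on $\Lambda_j\cap U(v_j)$, which has at most $q=(2L^4+1)^d$ sites. Let $\tilde p_j$ be the probability that it returns $\sigma_{v_j}=+1$. By Observation~\ref{obs} and Lemma~\ref{lem:local}, we have $|\tilde p_j-p_j|\le\e^{-L}+2q\e^{-L/3}$. Since $p_j\ge1/\kappa$, for large $L$,
\[
|\tilde p_j/p_j-1|\le\e^{-L/5}\le\eps/(10n).
\]
Thus $\prod_j\tilde p_j$ is within a factor $\e^{\eps/8}$ of $\prod_jp_j$.

Estimate each $\tilde p_j$ by the mean of $N=\lceil1000n\kappa/\eps^2\rceil$ independent samples. The product of the means has relative variance at most $(1+2\kappa/N)^n-1\le\eps^2/400$. By Chebyshev's inequality, its relative error is at most $\eps/10$ with probability at least $3/4$. Substituting it into~\eqref{eq:prod} gives a randomized $\eps$-approximation. There are $nN$ samples, and each takes time $\exp(O(L^{1-\delta/2}))$.
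\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wsm}]
The hypothesis implies that the infinite-volume Gibbs distribution $\nu$ is almost surely unique. Let $L\ge\ln n$ be a large integer, and let $r=\lceil C'L\rceil$ for a large constant $C'$. By Markov's inequality and the tail bound for the fields, with probability at least $1-2\e^{-2L}$, we have $\sum_{v\in\Lambda}I_r(v)\le\e^{-L}$ and $|h_u|\le L$ for all $u$ within distance $r$ of $\Lambda$. A union bound gives this for all such $L$ with probability at least $1-1/n$. We use $L=\lceil\ln(n/\eps)\rceil+O(1)$.

Sample the spins at $v_1,\dots,v_n$ in turn. For $v_j$, use Lemma~\ref{lem:block} on the cube $B$ of radius $r$ around $v_j$, with plus boundary and with the earlier spins in $B$ fixed. Let $p_j^+(X)$ be the probability of $+1$ in this cube when the earlier spins are those of $X$. Let $p_j(X)$ be the conditional probability of $+1$ under $\nu$, given all earlier spins.

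By monotonicity, $p_j^+\ge p_j$, the function $p_j^+$ is increasing, and $\nu\preceq\mu_B$ on $B$. For $X\sim\nu$, it follows that
\[
\E[|p_j^+(X)-p_j(X)|]\le\mu_B(\sigma_{v_j}=+1)-\nu(\sigma_{v_j}=+1)\le I_r(v_j).
\]
Coupling the output with $X$ spin by spin bounds the error by $\e^{-L}+n\e^{-3L}\le\eps$. The time is $n\exp(L^{(d-1)/3}(\ln L)^{O(1)})$, and $(d-1)/3<1$.
\end{proof}

\section{Appendix: Polymers in a Random Field}

We use the following standard facts about finite sets $W\subset\Z^d$ with $d\ge2$.
\begin{enumerate}
\item[(G1)] $|W|\le C|\partial W|^{d/(d-1)}$ and $|\partial W|\le|\partial_eW|\le2d|\partial W|$.
\item[(G2)] If $B$ is a box with sides at most $s$, then $\min\{|B\cap W|,|B\setminus W|\}$ is at most $Cs$ times the number of edges of $\partial_eW$ inside $B$.
\item[(G3)] If $W$ and its complement are connected, then $\partial W$ is $*$-connected~\cite{Tim}. Moreover, $\partial W$ meets every layer that $W$ meets, so $W$ has $\ell_\infty$-diameter less than $|\partial W|$.
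\end{enumerate}
Let $\fil(S)$ be the complement of the infinite component of $\Z^d\setminus S$. Each component of $\fil(S)$ has connected complement, and $\partial\,\fil(S)\subseteq S$. If $S$ is a union of components of $M(\sigma)$, then every edge leaving $\fil(S)$ has $\sigma_u\sigma_v=-1$. If $S$ lies in a cube, then so does $\fil(S)$.

\begin{proof}[Proof of Lemma~\ref{lem:peierls}]
For $W\subseteq\Lambda$, let $h^W$ and $\sigma^W$ arise by changing all signs on $W$, and let $\Delta_W=\beta^{-1}\ln(Z(h^W)/Z(h))$. Flipping both the spins and the fields changes only the terms of $\partial_eW$. Therefore,
\begin{equation}\label{eq:flip}
\mu_h(\sigma)=\e^{-2\beta g(W,\sigma)+\beta\Delta_W}\,\mu_{h^W}(\sigma^W).
\end{equation}

\emph{Increments.} The function $\Phi=\beta^{-1}\ln Z$ is $1$-Lipschitz in each field. Let $G$ be $1$-Lipschitz, and let $h_v'$ be an independent copy of $h_v$. Then
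\[
\E\big[\e^{\lambda(G(h_v)-\E G(h_v))}\big]\le\E\big[\cosh(\lambda(h_v-h_v'))\big]\le\e^{\lambda^2\eta^2}.
\]
Let $D=W\triangle W'$ and condition on the fields outside $D$. By symmetry, $\Phi(h^W)$ and $\Phi(h^{W'})$ have the same conditional mean. Applying the last bound to their martingale differences, and then Cauchy--Schwarz, gives
\begin{equation}\label{eq:subg}
\E\big[\e^{\lambda(\Delta_W-\Delta_{W'})}\big]\le\e^{4\lambda^2\eta^2|W\triangle W'|}.
\end{equation}

\emph{Coarse graining.} Let $W\in\cW(R,k)$, with $F$ as in the definition. For $\ell\ge0$, tile $\Z^d$ by cubes of side $2^\ell$. Let $W_\ell$ be the union of the cubes that have more than half of their sites in $W$, so that $W_0=W$. By (G2), $|W\triangle W_\ell|\le C2^\ell k$.

The set $W_\ell$ is determined by the ordered pairs of adjacent cubes of which only the first lies in $W_\ell$. By (G2), the union of such a pair contains at least $c2^{\ell(d-1)}$ edges of $\partial_eW$. Thus there are at most $N=\lfloor Ck2^{-\ell(d-1)}\rfloor$ pairs. If $N=0$, then $W_\ell$ is empty. Otherwise, mark one site of $F$ in each pair, with repetitions so that there are exactly $N$ marks unless $W_\ell$ is empty. A marked site determines its pair up to $4d$ choices.

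To count the possible marks, take a spanning forest of $F$ under $*$-adjacency whose trees are rooted in $R$. Jump through $R$ in a fixed order, and make a depth-first tour of each tree when its root is reached. This takes at most $3k$ moves. Suppose that $t_i$ moves lead from the previous mark to the $i$-th one. Then the $i$-th mark is determined by the number of jumps among these moves and a displacement in $[-t_i,t_i]^d$. The displacement is taken from the previous mark if there is no jump, and from the current root otherwise. This leaves at most $(2t_i+1)^{d+1}$ choices. There are at most $\binom{3k+N}{N}$ sequences $(t_i)$. By concavity of the logarithm,
\begin{equation}\label{eq:entropy}
\ln\big|\{W_\ell\mid W\in\cW(R,k)\}\big|\le CN\ln(2+k/N)\le C(\ell+1)k2^{-\ell(d-1)}.
\end{equation}
In particular, $|\cW(R,k)|\le\e^{Ck}$.

\emph{Chaining.} Let $\cW'$ consist of the sets in $\cW(R,k)$ that lie in $\Lambda$ and have at most $V$ sites. It contains $\emptyset$, and $\Delta_\emptyset=0$. Give it the metric $\eta|W\triangle W'|^{1/2}$, in which its diameter is at most $\eta\sqrt{2V}$. Let $\mathcal N(x)$ be its covering number at radius $x$. By~\eqref{eq:subg} and the tail form of Dudley's inequality~\cite[Theorem~8.1.6]{Ver}, with probability at least $1-2\e^{-u^2}$,
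\[
\max_{W\in\cW'}|\Delta_W|\le C\int_0^\infty\sqrt{\ln\mathcal N(x)}\,\mathrm dx+Cu\eta\sqrt V.
\]
Sets with the same $W_\ell$ are at distance at most $C\eta\sqrt{2^\ell k}$. By~\eqref{eq:entropy}, the integral is at most
\[
C\eta k\sum_{\ell\ge0}\sqrt{\ell+1}\;2^{-\ell(d-2)/2}\le C\eta k,
\]
because $d\ge3$. Take $u=ck/(\eta\sqrt V)$ with $c$ small. For small $\eta$, the maximum is then at most $k/4$.

On this event, \eqref{eq:flip} gives $\mu_h(g(W,\sigma)\ge k/4)\le\e^{-\beta k/4}$ for all $W\in\cW'$. A union bound gives $\mu_h(E(R,k,V))\le\e^{Ck-\beta k/4}\le\e^{-\beta k/8}$ for large $\beta$. If $V\ge k$, then $k^2/V\le k$, and \eqref{eq:avg} follows for $\beta\ge8$ and small $\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Let $K$ be the polymer containing $v$, if there is one, and let $\bar K=\fil(K)$. Let $W$ be the union of those components of $\fil(K\cap M(\sigma))$ that meet $\partial\bar K$. Define $W'$ in the same way from $\sigma'$. Both sets lie in $\bar K\subseteq\Lambda$. Every edge leaving $W$ has opposite spins in $\sigma$, and every edge leaving $W'$ has opposite spins in $\sigma'$.

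Let $F=\partial W\cup\partial W'$ and $k=|F|$. Every site of $\partial\bar K$ lies in $K$ and has a neighbor outside $\bar K$, so $\partial\bar K\subseteq F$. By (G3), $\partial\bar K$ is $*$-connected. So is the boundary of each component of $W$ and $W'$, and each such boundary meets $\partial\bar K$. Hence $F$ is $*$-connected. It lies within distance $k$ of $v$.

\emph{Step 1: the surface is small.} One of $\partial W$ and $\partial W'$ has at least $k/2$ sites. If it is $\partial W$, then $g(W,\sigma)\ge k/2$, and $|W|\le Ck^{d/(d-1)}$ by (G1). Thus $\sigma$ or $\sigma'$ lies in $E(\{x\},k,Ck^{d/(d-1)})$ for one of at most $(2k+1)^d$ sites $x$. By~\eqref{eq:avg}, a given value of $k$ has probability at most $6(2k+1)^d\exp(-ck^{(d-2)/(d-1)})$. Summing over $k$ shows that, with probability at least $1-\e^{-4L}$,
\begin{equation}\label{eq:surface}
k\le CL^{(d-1)/(d-2)}.
\end{equation}
We assume~\eqref{eq:surface} from now on. By (G1), it implies $|K|\le CL^{d/(d-2)}\le L^4$.

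Suppose that $K$ is not thin. Then there are $\rho$ consecutive parallel layers that each contain more than $a$ sites of $\bar K$. The boundary of $\bar K$ within a layer lies in $F$. By (G1) in dimension $d-1$, each of these layers contains at least $ca^{(d-2)/(d-1)}$ sites of $F$.

\emph{Step 2: $d\ge4$.} We obtain $k\ge c\rho a^{(d-2)/(d-1)}\ge cL^{(1-\delta)(d+1)/(d-1)}$. This contradicts~\eqref{eq:surface} for large $L$, because
\[
\frac{(d-1)^2}{(d+1)(d-2)}=1-\frac{d-3}{(d+1)(d-2)}\le1-\frac1{2(d+1)}<1-\delta.
\]

\emph{Step 3: $d=3$.} Here $k\le CL^2$ and $\rho=\lfloor L^{1.495}\rfloor$, and each of the $\rho$ layers contains at least $L^{0.498}$ sites of $F$. Let $N=\lfloor L^{0.2}\rfloor$ and $m=\lfloor L^{1.29}\rfloor$. A \emph{window} consists of $m$ consecutive layers. As $6Nm\le\rho$, the $\rho$ layers contain $2N$ disjoint triples of consecutive windows. Choose $N$ triples that each contain at most $k/N\le CL^{1.8}$ sites of $F$.

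In the first and the last window of each chosen triple, choose an \emph{end layer} with at most $k/(Nm)\le CL^{0.51}$ sites of $F$. The two end layers and all layers between them form a \emph{slab}. Let $S$ be the union of the $N$ slabs. Let $R$ be the set of sites of $F$ in end layers, and let $H$ be the set of sites of $\bar K$ in end layers. Each slab contains a full window, and (G1) applies within each end layer. Therefore,
\[
|F\cap S|\ge NmL^{0.498}\ge L^{1.98},\qquad|R|\le CL^{0.71},\qquad|H|\le CL^{1.22}.
\]

Put $F'=(F\cap S)\cup H$ and $k'=|F'|$. Every $*$-component of $F'$ meets $R$. Indeed, from a site of $F\cap S$ we can follow a $*$-path in $F$ until it first reaches an end layer. From a site of $H$ we can walk within its layer to the boundary of $\bar K$.

By symmetry between $\sigma$ and $\sigma'$, assume that $|\partial W\cap S|\ge|F\cap S|/2$, and consider the set $W\cap S$. Its boundary lies in $F'$, so $W\cap S\in\cW(R,k')$. At least $|\partial W\cap S|$ of its boundary edges leave $W$, and these have opposite spins. Its other boundary edges start in $H$, so there are at most $2|H|$ of them. For large $L$, it follows that
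\[
g(W\cap S,\sigma)\ge|F\cap S|/2-2|H|\ge k'/4.
\]
If a slab contains $j$ sites of $F'$, then $j\le CL^{1.8}$. By (G1), the slab contains at most $Cj^{3/2}\le CL^{0.9}j$ sites of $W$. Hence $|W\cap S|\le CL^{0.9}k'$.

We have shown that $\sigma$ or $\sigma'$ lies in $E(R,k',CL^{0.9}k')$ with $k'\ge L^{1.98}$. For fixed $R$ and $k'$, this has probability at most $6\exp(-cL^{1.08})$ by~\eqref{eq:avg}. The roots lie within distance $CL^2$ of $v$, and $k'\le CL^2$. Thus there are at most $\exp(CL^{0.71}\ln L)$ choices of $(R,k')$. The total probability is at most $\e^{-4L}$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rfim}]
Embed $\Lambda$ in a cube $\Lambda'$ and extend $h$ by zero, which gives a random field of the same strength. By~\eqref{eq:mono}, we can couple the two models so that each polymer in $\Lambda$ is contained in a polymer in $\Lambda'$. Let $L\ge\ln n$ be large. By Lemma~\ref{lem:thin} and a union bound over $v\in\Lambda$, the probability that some polymer in $\Lambda$ is not thin, averaged over $h$, is at most $2\e^{-3L}$.

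By Markov's inequality, this probability exceeds $\e^{-L}$ only for a set of fields of probability at most $2\e^{-2L}$. Also, $\max_v|h_v|>a$ has probability at most $2n\exp(-a^2/(2\eta^2))\le\e^{-2L}$. For large $L_0$, the sum of $3\e^{-2L}$ over all integers $L\ge\max\{L_0,\ln n\}$ is at most $1/n$.
\end{proof}

\section{Appendix: Slow Mixing of Chains With Small Moves}

\begin{proof}[Proof of Lemma~\ref{lem:vol}]
Let $p=d/(d-1)$, $\gamma=(p-1)/2$, $u=\alpha r^d$, and $J=\lfloor(\log_2u)/p\rfloor$. Consider the components of $\fil(M(\sigma))$ that meet $Q$. Such a component has \emph{class} $j$ if the size of its boundary lies in $[2^j,2^{j+1})$. It then has at most $C2^{jp}$ sites. For a small constant $c_1=c_1(d)$, let
\[
t_j=\big\lceil c_1(2^{-\gamma j}+2^{-\gamma(J-j)})\,2^{(J-j)p}\big\rceil\quad\text{for }j<J,\qquad t_j=1\quad\text{for }j\ge J.
\]
If every class $j$ has fewer than $t_j$ members, then the components have at most $Cc_12^{Jp}\le u$ sites in total. So if $|M(\sigma)\cap Q|>u$, some class $j$ has at least $t_j$ members. Taking their union over exactly $t_j$ members shows that $\sigma\in E(R,k_j,V_j)$. Here $k_j=t_j2^{j+1}$, $V_j=Ct_j2^{jp}$, and $R$ consists of one boundary site of each member.

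If $j<J$ and $\alpha$ is small, no member contains $Q$, so we can choose $R\subseteq Q$. This leaves at most $(\e r^d/t_j)^{t_j}$ choices, where $r^d/t_j\le C\alpha^{-1}2^{j(p+\gamma)}$. If $j\ge J$, the single root lies within distance $2^{j+1}$ of $Q$. In both cases, there are at most $\exp(C\ln(1/\alpha)(j+1)t_j)$ choices of $R$.

Since $p\le3/2$, we have $k_j^2/V_j\ge ct_j2^{j/2}$. For $\beta$ large and $\eta$ small in terms of $\alpha$, both bounds of Lemma~\ref{lem:peierls} absorb the union bound over $R$. Thus, except on a set of fields of probability at most $2\exp(-t_j2^{j/2})\le2\exp(-\sqrt{k_j/2})$, class $j$ has at least $t_j$ members with $\mu_h$-probability at most $\e^{-\beta k_j/16}$.

Finally, $k_j\ge c2^{J+\gamma|J-j|}$ and $2^J\ge u^{1/p}/2$. Summing both bounds over $j$ proves the lemma, with a constant $c_0$ that depends only on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
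Fix $\alpha\le1/6$ small enough for Lemma~\ref{lem:vol} and such that $c_0\alpha^{-1/d}\ge20d+1$. Then choose $\beta_0$ and $\eta_0$ as in that lemma. Let
\[
r=\big\lfloor(\eta^2\ln n/(50d^2))^{1/(d-2)}\big\rfloor.
\]
For a cube $Q\subseteq\Lambda$ of side $r$, write $x=x(\sigma)=|M(\sigma)\cap Q|/r^d$.

\emph{A shifted field has a bottleneck.} Fix $Q$. With probability $1-o(1)$, the conclusion of Lemma~\ref{lem:vol} holds for both $h$ and $h^Q$, and $\Delta_Q\ge-r^{d-1}$ by~\eqref{eq:subg}. Since $|\partial_eQ|=2dr^{d-1}$, equation~\eqref{eq:flip} then gives
\[
\mu_h(x\ge1-\alpha)\ge\tfrac12\exp(-\beta(4d+1)r^{d-1}).
\]
Let $\tilde h$ arise from $h$ by subtracting $5d/r$ on $Q$. Then $\mu_{\tilde h}(\sigma)$ is proportional to $\mu_h(\sigma)\exp(10d\beta xr^{d-1})$. Using $10d(1-3\alpha)\ge4d+2$ for the first bound and the choice of $\alpha$ for the second, we get
\begin{equation}\label{eq:bottleneck}
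\mu_{\tilde h}(x\le2\alpha)\le2\e^{-\beta r^{d-1}}\qquad\text{and}\qquad
\frac{\mu_{\tilde h}(\alpha<x\le2\alpha)}{\mu_{\tilde h}(x\le\alpha)}\le2\e^{-\beta\alpha r^{d-1}}.
\end{equation}

\emph{A typical field looks shifted.} Choose $Q$ uniformly from $m\ge n/(2r)^d$ disjoint cubes. The $\chi^2$-divergence of the law of $\tilde h$ from the law of $h$ is $(\e^\lambda-1)/m$, where $\lambda=25d^2r^{d-2}/\eta^2\le\frac12\ln n$. This tends to $0$. Hence, with probability $1-o(1)$, the unshifted distribution $\mu=\mu_h$ satisfies~\eqref{eq:bottleneck} for some cube $Q$.

\emph{Escape is slow.} Consider a chain with stationary distribution $\mu$ that changes at most $\alpha r^d$ spins per step. Start it from $\mu$ conditioned on $x\le\alpha$. At all times, its law is at most $\mu/\mu(x\le\alpha)$ pointwise. To leave the set $\{x\le\alpha\}$, it must visit $\{\alpha<x\le2\alpha\}$. By~\eqref{eq:bottleneck}, it stays in $\{x\le\alpha\}$ for $\lfloor\e^{\beta\alpha r^{d-1}}/8\rfloor$ steps with probability at least $3/4$, while $\mu(x\le\alpha)=o(1)$. This proves the bound on the mixing time.

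Glauber dynamics is monotone, and $\{x\le\alpha\}$ is an increasing event. The chain started from the all-plus configuration therefore stays in this set with at least the same probability.
\end{proof}

\end{document}
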